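\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{palatino}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sm}{sm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{rethm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title{Deletion codes beyond the Gilbert--Varshamov bound\\ in the high-noise regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\thispagestyle{empty}

\begin{abstract}
The standard benchmark for codes that correct a constant fraction of worst-case deletions is the greedy, or Gilbert--Varshamov (GV), bound. We show that it can be exceeded by a constant factor in the rate when the noise is high. For a $1-\eps$ fraction of deletions and an alphabet of size $q=\eps^{-c}$, the GV bound gives rate $(1-2/c-o(1))\eps$, while no code has rate above $(1-1/c+o(1))\eps$. We prove the following:
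\begin{enumerate}
\item[(i)] For every $c>7/2$ there are explicit, polynomial-time decodable codes of rate $(1-\frac{3}{2c}-o(1))\eps$. For each fixed small $\eps$ and every large enough $q$, these codes are exponentially larger than the GV bound.
\item[(ii)] Polynomial-time decodable codes of rate $\poly(\eps)$ exist over alphabets of size $O(\eps^{-3/2})$, well below the size $\eps^{-2}$ at which random codes stop working.
\item[(iii)] Every family of codes has rate $O(q^2\eps^4)$, so rate $\Omega(\eps)$ is impossible when $c<3/2$.
\end{enumerate}
The first result is an analogue for deletions of the Tsfasman--Vl\u{a}du\c{t}--Zink theorem. It closes half of the gap between the GV bound and the packing bound.
\end{abstract}

\newpage
\section{Introduction}

This paper is about the best possible rate of a code that corrects a $1-\eps$ fraction of worst-case deletions over a fixed alphabet of size $q$. The receiver sees $\eps n$ of the $n$ transmitted symbols, in their original order, but is not told where they came from. If the positions were known, the problem would be erasure correction. There, algebraic-geometric codes have rate $\eps-O(1/\sqrt q)$, essentially the Singleton bound, and Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ} used them to show that greedy and random codes are not optimal. We ask whether the same is true for deletions.

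To isolate the price of the missing positions, write the rate as
\begin{equation}\label{eq:alpha}
R=\eps\left(1-\alpha\cdot\frac{\log(1/\eps)}{\log q}\right).
\end{equation}
Thus each received symbol loses $\alpha\log(1/\eps)$ of its $\log q$ bits. A packing argument shows $\alpha\ge 1-o(1)$ as $\eps\to0$~\cite{HSS}: the location of a surviving symbol is worth about $\log(1/\eps)$ bits, and these must be paid for. The greedy construction, which goes back to Levenshtein~\cite{Lev66} and was worked out in this regime by Guruswami and Wang~\cite{GW}, gives $\alpha=2+o(1)$. It pays twice, once for each of two confusable codewords. Sharper versions of the greedy bound~\cite{Lev02,Yas} do not change this constant.

Work on efficient codes has aimed to match the greedy bound. Guruswami and Wang~\cite{GW} obtained rate $\Omega(\eps^2)$ over alphabets of size $\poly(1/\eps)$, and Guruswami and Li~\cite{GL} treated insertions too. Haeupler and Shahrasbi~\cite{HS,HSsurvey} approached the Singleton bound by attaching a fixed index, a synchronization string, to a code for Hamming errors. The best published indices need $\Theta(\eps^{-2})$ letters~\cite{CHLSW}, so this route also stops at $\alpha=2$. Algebraic-geometric codes have been used directly as linear deletion codes~\cite{VHT}, but linearity costs half of the rate.

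The greedy bound has been improved in two other settings. For a constant \emph{number} of deletions, Alon, Bourla, Graham, He and Kravitz~\cite{ABGHK} gained a logarithmic factor in the code size, and En Gad~\cite{EnGad} recently gained a polynomial factor. At the other extreme, the greedy bound is vacuous for $q<\eps^{-2}$, because two random words have a common subsequence of length about $2n/\sqrt q$~\cite{KLM}. Bukh, Guruswami and H{\aa}stad~\cite{BGH} showed that positive rate is nevertheless possible once $q\ge2/\eps$ (see~\cite{GHL} for a limitation). The rate of their codes is exponentially small in $1/\eps$. To our knowledge, no code with $\alpha$ bounded below $2$ was known for any $q\ge\eps^{-2}$, even nonconstructively.

\subsection{Our results}

Our main theorem achieves $\alpha=3/2+o(1)$, with efficient algorithms.

\begin{rethm}[Theorem~\ref{thm:main}]
There is an absolute constant $A$ with the following property. Let $0<\eps\le1/4$ and $q\ge(A\eps^{-1}\log(1/\eps))^{7/2}$. Then there is an infinite family of codes over $[q]$ that correct a $1-\eps$ fraction of deletions and have rate at least
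\[
\eps\left(1-\frac{\frac32\log(1/\eps)+\frac32\log\log(1/\eps)+A}{\log q}\right).
\]
The codes can be constructed, encoded and decoded in time polynomial in the block length.
\end{rethm}

For instance, when $q=\eps^{-4}$ the greedy bound gives rate about $\eps/2$, our codes have rate about $5\eps/8$, and the packing bound is about $3\eps/4$. There is no upper limit on $q$ in the theorem. For every small fixed $\eps$ and every large enough $q$, the number of codewords exceeds the greedy bound by a factor of $(1/\eps)^{(1/2-o(1))\eps n}$.

The same ideas give codes of polynomial rate over alphabets too small for random codes.

\begin{rethm}[Theorem~\ref{thm:small}]
Let $0<\eps\le1/4$. Over an alphabet of size $O(\eps^{-3/2})$ there is an infinite family of codes of rate $\Omega(\eps^4/\log(1/\eps))$ that correct a $1-\eps$ fraction of deletions. They can be constructed, encoded and decoded in time $n^{\poly(1/\eps)}$.
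\end{rethm}

The exponent $3/2$ also appears in an upper bound that holds for all codes.

\begin{rethm}[Theorem~\ref{thm:upper}]
Every infinite family of codes over $[q]$ that correct a $1-\eps$ fraction of deletions has asymptotic rate $O(q^2\eps^4)$.
\end{rethm}

So for $q=\eps^{-c}$ with $1<c<3/2$, the rate is polynomially smaller than both the Singleton and the packing bound. The proof also shows that the alphabet in Theorem~\ref{thm:small} is optimal, up to a constant factor, among codes of positive rate in which a letter occurs only a bounded number of times in any $1/\eps$ consecutive positions.

We do not determine the optimal $\alpha$, which we leave between $1$ and $3/2$. We also do not rule out polynomial rate for general codes when $c<3/2$.

\medskip\noindent{\bf Construction approach.}
We follow the indexing method of~\cite{HS}. The data is protected by algebraic-geometric codes, which lose almost nothing, so $\alpha$ is determined by the size of the index alphabet. A word can serve as an index if it has no long common subsequence with itself at shifted positions. We build such words over $O(\eps^{-3/2})$ letters by listing planes of $\F_p^3$, in such a way that any two planes traverse their common line in nearly opposite directions. Most repeated letters are then useless for forming a common subsequence. This reversal, and the use of substitution to pass to long words, come from work on permutations by Beame, Blais and Huynh-Ngoc~\cite{BBH} and Bukh and Zhou~\cite{BZ}. The recursion in~\cite{BZ} assumes a family of permutations that is not constructed there. We instead allow planes to repeat, and vary the order inside each occurrence.

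For very large $q$, one index of fixed size leaves too many misplaced symbols. We therefore split the data into layers, and let each decoded layer act as a more accurate index for the next. Data is made usable as an index by adding a pseudorandom mask, a device used by Cheng, Jin, Li and Wu~\cite{CJLW}.

\subsection{Organization}

Section~\ref{sec:exis} recalls the known bounds and collects our tools. Section~\ref{sec:index} constructs the words on which both of our codes rest. Section~\ref{sec:main} proves the main theorem, Section~\ref{sec:small} treats small alphabets, and Section~\ref{sec:upper} proves the upper bound. Section~\ref{sec:open} lists open problems. The proofs of the tools are in the appendix.

\section{Existential bounds and basic tools}\label{sec:exis}

Logarithms are binary, $h$ is the binary entropy function, and $[q]=\{1,\dots,q\}$. The rate of $C\subseteq[q]^n$ is $\log|C|/(n\log q)$. The code corrects a $1-\eps$ fraction of deletions exactly when $\LCS(u,v)<\eps n$ for all distinct $u,v\in C$, where $\LCS$ is the length of a longest common subsequence. Let $R_q(\eps)$ be the largest limiting rate of such codes as $n\to\infty$. The two benchmarks are as follows.

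\begin{prop}[\cite{Lev66,GW,HSS}]\label{prop:bench}
For $q\ge1/\eps$,
\[
\eps-\frac{2h(\eps)}{\log q}\ \le\ R_q(\eps)\ \le\ \eps\left(1-\frac{\log(1/\eps)-1}{\log q}\right).
\]
\end{prop}

\begin{rmk}
The factor $2$ is not caused by loose counting. For $q\ge\eps^{-2}$, two random words share a letter in each of $\eps n$ aligned windows with probability $(\Omega(1/(\eps^2q)))^{\eps n}$. So the greedy estimate of the number of confusable pairs is correct up to a factor $2^{O(\eps n)}$.
\end{rmk}

Our recursion needs a version of $\LCS$ in which a position may be used more than once.

\begin{defn}
A \emph{match} of words $u,v$ is a pair $(i,j)$ with $u_i=v_j$. A \emph{chain} is a set of pairs that is totally ordered by the coordinatewise order. It is \emph{strict} if no two of its pairs share a first or a second coordinate, and \emph{off-diagonal} if it has no pair $(i,i)$.

We write $\ch(u,v)$ for the size of a largest chain of matches of $u,v$. For one word $u$, we write $\ch(u)$ for the size of a largest off-diagonal chain of matches of $u$ with itself, and $\sm(u)$ for the size of a largest strict one.
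\end{defn}

Clearly $\LCS(u,v)\le\ch(u,v)$ and $\sm(u)\le\ch(u)$. A chain in $[n]\times[n]$ has fewer than $2n$ elements. The quantity $\sm$ is the self-matching number of~\cite{HS}, and the next lemma is the reason it matters.

\begin{lemma}[\cite{HS}]\label{lem:align}
Let $y$ be the subsequence of $u$ at positions $i_1<\dots<i_r$, and let $j_1<\dots<j_r$ be any embedding of $y$ in $u$. Then $j_t\ne i_t$ for at most $\sm(u)$ values of $t$.
\end{lemma}
\begin{proof}
The pairs $(i_t,j_t)$ with $i_t\ne j_t$ form a strict off-diagonal chain of matches.
\end{proof}

Any word can be given a small self-matching number by adding one of a few masks.

\begin{lemma}\label{lem:mask}
Let $m\ge20$ and let $n$ be large in terms of $m$. There is a list of $2^{O(m)}n^{O(1)}$ words $z\in(\F_2^m)^n$ such that for every $c\in(\F_2^m)^n$, some $z$ in the list satisfies $\sm(c+z)\le3\cdot2^{-m/4}n$. The list, and a suitable $z$ for a given $c$, can be computed in time $2^{O(m)}n^{O(1)}$.
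\end{lemma}

\begin{cor}\label{cor:crude}
For $0<\eta<1$ and all large $n$, a word $\sigma$ of length $n$ with $\ch(\sigma)\le\eta n$, over an alphabet of size $O(\eta^{-5})$, can be computed in polynomial time.
\end{cor}

Finally, we use the following form of the standard results on algebraic-geometric codes.

\begin{thm}[\cite{GS,Shum,SV}]\label{thm:ag}
Let $Q=2^m$ with $m\ge4$ even, let $n$ be a large power of $\sqrt Q$, and let $0\le d\le n$ be an integer. There is a linear code in $\F_Q^n$ of dimension at least $n-d-3n/\sqrt Q$ that can be constructed in time $\poly(n)$, and decoded in time $\poly(n)$ from $e$ errors and $s$ erasures whenever $2e+s\le d$.
\end{thm}

\section{Words with short chains}\label{sec:index}

This section proves the following statement. Part (a) supplies the index for Section~\ref{sec:main}, and part (b) supplies the inner code for Section~\ref{sec:small}.

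\begin{thm}\label{thm:words}
There is an absolute constant $K$ such that for every $q\ge2$ there is an integer $T$, with $q\le T\le q^2$, for which the following hold for all large $N$, where $n=TN$.
\begin{enumerate}
\item[(a)] A word $S\in[q]^n$ with $\ch(S)\le Kq^{-2/3}n$ can be computed in time $\poly(n)$.
\item[(b)] A set of $2^N$ words in $[q]^n$, any two of which satisfy $\ch(u,v)\le Kq^{-2/3}n$, can be computed in time $2^{\poly(q)N}$.
\end{enumerate}
\end{thm}

Every long word over $q$ letters contains two disjoint equal subsequences of length $\Omega(q^{-2/3}n)$~\cite{BZ}. So the exponent in (a) cannot be improved.

\subsection{Sweeping a plane}

Let $p$ be a prime. Our letters are the $p^3$ polynomials $a=a_0+a_1X+a_2X^2$ over $\F_p$. For $v,b\in\F_p$, call $H=\{a:a(v)=b\}$ a \emph{plane} with \emph{direction} $v$. There are $p^2$ planes, each with $p^2$ letters.

The \emph{slope} of $a\in H$ is the derivative $s_H(a)=a'(v)$, regarded as an integer in $\{0,\dots,p-1\}$. Since $a=a(v)+a'(v)(X-v)+a_2(X-v)^2$, a letter of $H$ is determined by its slope and $a_2$.

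Given an integer $D\ge1$, split $H$ into \emph{bands} according to the value of $\lfloor s_H(a)/D\rfloor$. A \emph{$D$-sweep} of $H$ is a word that lists each letter of $H$ once, going through the bands in increasing order. The order inside a band is arbitrary.

\begin{lemma}\label{lem:sweep}
Two $D$-sweeps of different planes have $\LCS$ at most $2D$.
\end{lemma}
\begin{proof}
Planes with the same direction are disjoint, so let $H,H'$ have directions $v\ne v'$. Their intersection is a line $\{a^*+t(X-v)(X-v'):t\in\F_p\}$. Modulo $p$, increasing $t$ by one adds $v-v'$ to $s_H$ and $v'-v$ to $s_{H'}$. Hence both slopes are injective on the line, and every band of either plane contains at most $D$ of its letters. Also, $s_H+s_{H'}$ is constant modulo $p$ on the line, so as an integer it takes at most two values.

Consider the letters of a common subsequence on which this sum has one given value, and let $a$ and $\tilde a$ be the first and last of them. If they lay in different bands of $H$ and also in different bands of $H'$, both slopes would be larger at $\tilde a$ than at $a$, which is impossible. So they share a band in one of the planes. That band contains all the letters under consideration, and so there are at most $D$ of them.
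\end{proof}

\subsection{Sweeping the same plane twice}

We next choose the orders inside the bands so that different sweeps of one plane are also far apart. The first case in the following proof is a version of the construction in~\cite{BZ}. The bound obtained is below the value $\sqrt k$ conjectured there for all distributions.

\begin{lemma}\label{lem:perm}
For every $k\ge1$ there is a distribution on the permutations of a $k$-element set under which two independent samples have expected $\LCS$ at most $16k^{1/3}$.
\end{lemma}
\begin{proof}
Take a prime $r$ with $k^{1/3}\le r\le2k^{1/3}$. It suffices to order the $r^3$ polynomials of degree at most $2$ over $\F_r$, and then restrict to $k$ of them. Choose $v\in\F_r$ and two permutations $\rho,\tau$ of $\{0,\dots,r-1\}$, uniformly and independently. Sort the polynomials lexicographically by
\[
\bigl(\rho(a(v)),\ a'(v),\ \tau(a_2)\bigr).
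\]
The result is a concatenation of $1$-sweeps of the $r$ planes with direction $v$.

Suppose two samples have different directions. A common subsequence passes through fewer than $2r$ pairs of planes, so by Lemma~\ref{lem:sweep} it has length at most $4r$.

With probability $1/r$ the directions agree. Let $L_1$ be the $\LCS$ of the two orders given by the permutations $\rho$, and define $L_2$ likewise from the permutations $\tau$. A common subsequence meets at most $L_1$ planes. In each of them it uses at most $r$ slopes, with at most $L_2$ letters per slope. The variables $L_1,L_2$ are independent, and each has mean at most $2\sqrt r$~\cite{Pilpel}. So the conditional expectation of the $\LCS$ is at most $4r^2$.

In total the expectation is at most $4r+4r^2/r=8r\le16k^{1/3}$.
\end{proof}

From now on fix $D=2^{18}$, and put $t=192D^{-2/3}p^{4/3}$.

\begin{lemma}\label{lem:labels}
For every large enough prime $p$ there are a set $\Lambda$ of $p^{13}$ labels and a $D$-sweep $G(H,\lambda)$ for each plane $H$ and each $\lambda\in\Lambda$, such that
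\[
\LCS\bigl(G(H,\lambda),G(H,\mu)\bigr)\le t\qquad\text{whenever }\lambda\ne\mu.
\]
They can be found in time $2^{\poly(p)}$.
\end{lemma}
\begin{proof}
Within a band, a letter is identified by the pair $(s_H(a)\bmod D,\ a_2)$, which ranges over a set of size $Dp$ that does not depend on $H$. For each label and each of the $\lceil p/D\rceil\le2p/D$ band numbers, draw a permutation of this set independently from Lemma~\ref{lem:perm}. Use it to order that band in every plane.

Fix $\lambda\ne\mu$. For every $H$, the $\LCS$ in question is at most the sum, over the band numbers, of the $\LCS$ of the two permutations drawn. The summands are independent and lie in $[0,Dp]$. The sum has mean at most $(2p/D)\cdot16(Dp)^{1/3}=t/6$. By the Chernoff bound it exceeds $t$ with probability at most $2^{-t/(Dp)}=2^{-\Omega(p^{1/3})}$. For large $p$ this is less than $p^{-26}$, so some choice works for all pairs of labels. Exhaustive search finds one.
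\end{proof}

\subsection{The recursion}

Let $x$ be a word of length $n'$ whose letters are planes, and let $\lambda\in\Lambda^{n'}$. Their \emph{expansion} is the word
\[
E(x,\lambda)=G(x_1,\lambda_1)\,G(x_2,\lambda_2)\cdots G(x_{n'},\lambda_{n'}),
\]
of length $p^2n'$ over $p^3$ letters. The labels affect only the order of the letters, so the size of $\Lambda$ costs nothing in the alphabet.

\begin{lemma}\label{lem:expand}
For all $x,y,\lambda,\mu$ of length $n'$,
\begin{align*}
\ch\bigl(E(x,\lambda),E(y,\mu)\bigr)&\le4Dn'+t\,\ch(x,y)+p^2\ch(\lambda,\mu),\\
\ch\bigl(E(x,\lambda)\bigr)&\le4Dn'+t\,\ch(x)+p^2\ch(\lambda).
\end{align*}
\end{lemma}
\begin{proof}
Take a chain of matches of the two expansions. Call $(i,j)$ a \emph{cell} if the chain has a match between the $i$th sweep of the first word and the $j$th sweep of the second. The cells form a chain in $[n']\times[n']$. No sweep repeats a letter, so the matches in one cell form a common subsequence of the two sweeps. There are three kinds of cells.
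\begin{itemize}
\item[-] If $x_i\ne y_j$, the cell has at most $2D$ matches by Lemma~\ref{lem:sweep}. There are at most $2n'$ such cells.
\item[-] If $x_i=y_j$ and $\lambda_i\ne\mu_j$, it has at most $t$ matches by Lemma~\ref{lem:labels}. There are at most $\ch(x,y)$ such cells.
\item[-] Otherwise $\lambda_i=\mu_j$, and it has at most $p^2$ matches. There are at most $\ch(\lambda,\mu)$ such cells.
\end{itemize}
This proves the first bound. For the second, a sweep has only diagonal matches with itself. So the cells of an off-diagonal chain are themselves off-diagonal, and the same count applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:words}]
Let $q^*$ be a large absolute constant and put $K=\max\{32D+16,\ 2(q^*)^{2/3}\}$. We use induction on $q$. For $q\le q^*$ take $T=q^2$. Any words will do, since chains have fewer than $2n$ elements.

For $q>q^*$, choose a prime $p$ with $p^3\le q\le8p^3$. Apply the induction hypothesis to the alphabet of $p^2$ planes, obtaining $T'$ with $p^2\le T'\le p^4$. Put $T=p^2T'$. Then $q\le p^4\le T\le p^6\le q^2$, as $p\ge8$. Let $n'=T'N$, so that $n=p^2n'$.

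By Corollary~\ref{cor:crude} there is a word $\sigma$ of length $n'$ over $O(p^{10})$ letters with $\ch(\sigma)\le n'/p^2$. We identify its letters with labels. For (a), let $S=E(x,\sigma)$, where $x$ is the word from the induction hypothesis.

For (b), we need $2^N$ label words. Greedily choose words $c\in[6p^2]^{n'}$, any two of which agree in at most $n'/p^2$ positions. With $k=\lfloor n'/p^2\rfloor+1$, this yields at least
\[
(6p^2)^k\Big/\binom{n'}{k}\ \ge\ (6/e)^k\ \ge\ 2^{N}
\]
words, because $n'/p^2\ge N$. To $c$ associate the word $\lambda$ with $\lambda_i=(\sigma_i,c_i)$. Its alphabet has size $O(p^{12})$, so it can be identified with a subset of $\Lambda$. A chain of matches of two such words has at most $n'/p^2$ diagonal elements and at most $\ch(\sigma)$ others. Hence $\ch(\lambda,\mu)\le2n'/p^2$. Now pair the $2^N$ words of planes from the induction hypothesis with $2^N$ distinct label words, and expand each pair. The expansions are distinct, since a sweep determines its plane.

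In both parts, Lemma~\ref{lem:expand} bounds the relevant chains by
\[
4Dn'+t\cdot Kp^{-4/3}n'+2n'=\bigl(4D+2+192D^{-2/3}K\bigr)n'.
\]
We have $n'=n/p^2\le4q^{-2/3}n$ and $D^{2/3}=4096$. So this is at most
\[
\bigl(16D+8+\tfrac{768}{4096}K\bigr)q^{-2/3}n\le Kq^{-2/3}n.
\]
The recursion has depth $O(\log\log q)$, and each step runs within the stated time.
\end{proof}

\section{Coding beyond the Gilbert--Varshamov bound}\label{sec:main}

\subsection{Construction overview}

Suppose first that $q$ is polynomial in $1/\eps$. Send the symbols $(S_i,c_i)$, where $S$ comes from Theorem~\ref{thm:words}(a) and $c$ is a codeword from Theorem~\ref{thm:ag}. The decoder embeds the received first components in $S$, which places all but $\sm(S)$ of the surviving symbols correctly. It remains to correct $(1-\eps)n$ erasures and $\sm(S)$ errors. Making $\sm(S)$ slightly smaller than $\eps n$ takes about $\eps^{-3/2}$ index letters, and this is where $\alpha=3/2$ comes from.

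Each misplaced symbol costs two full data symbols, which becomes too expensive when $q$ is huge. So in general we cut the data symbol into layers whose sizes double. Only the first two layers are located with $S$. Every later layer is located with the layer before it, which by then is known to the decoder.

\subsection{The construction}

\begin{thm}\label{thm:main}
There is an absolute constant $A$ with the following property. Let $0<\eps\le1/4$ and $q\ge(A\eps^{-1}\log(1/\eps))^{7/2}$. Then there is an infinite family of codes over $[q]$ that correct a $1-\eps$ fraction of deletions and have rate at least
\[
\eps\left(1-\frac{\frac32\log(1/\eps)+\frac32\log\log(1/\eps)+A}{\log q}\right).
\]
The codes can be constructed, encoded and decoded in time polynomial in the block length.
\end{thm}

We define the code, and then deduce the theorem from Lemmas~\ref{lem:rate} and~\ref{lem:decode}.

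\medskip\noindent{\bf Parameters}:
Write $\ell=\log(1/\eps)\ge2$. The index alphabet has size $q_0=\lceil(4K\ell/\eps)^{3/2}\rceil$. Let $M$ be the largest even integer with $q_02^M\le q$. Then
\begin{equation}\label{eq:M}
M\ge\log q-\tfrac32\ell-\tfrac32\log\ell-O(1),\qquad\text{and}\qquad2^{M/2}\ge\ell/\eps
\end{equation}
if $A$ is large enough.

We split $M$ into even layer sizes $m_1,\dots,m_J$. Let $m^*$ be the least even integer that is at least $16\ell$. If $M<2m^*$, there is one layer, of size $M$. Otherwise let $J\ge2$ be the largest integer with $2^{J-1}m^*\le M$, and put
\[
m_1=m^*,\qquad m_j=2^{j-2}m^*\quad(2\le j<J),\qquad m_J=M-2^{J-2}m^*.
\]
In this case $2^{J-2}m^*\le m_J<3\cdot2^{J-2}m^*$. In all cases the first two layers have size $O(\ell)$, and $m_j\le6m_{j-1}$ for $j\ge3$. Define
\[
\gamma_1=\gamma_2=\frac{\eps}{2\ell},\qquad\gamma_j=3\cdot2^{-m_{j-1}/4}\quad(j\ge3).
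\]
All of these are at most $\eps/2$.

The block length $n$ is any large number that is a power of $2^{m_j/2}$ for every $j$. Let $C_j\subseteq\F_{2^{m_j}}^n$ be the code of Theorem~\ref{thm:ag} with $d=\lfloor(1-\eps+2\gamma_j)n\rfloor$. Let $S\in[q_0]^n$ be a prefix of the word given by Theorem~\ref{thm:words}(a) with $N=\lceil n/T\rceil$. That word has length at most $2n$, so
\[
\sm(S)\le2Kq_0^{-2/3}n\le\gamma_1n.
\]

\medskip\noindent{\bf The code}:
Divide the message among the $J$ layers, leaving some space free in the first.
\begin{itemize}
\item[-] For $j\ge2$, encode the $j$th part as $c^{(j)}\in C_j$.
\item[-] For $2\le j<J$, use Lemma~\ref{lem:mask} to find a mask $z^{(j)}$ with $\sm(c^{(j)}+z^{(j)})\le\gamma_{j+1}n$. The first and last layers have the zero mask.
\item[-] Encode the first part, together with the positions of the chosen masks in their lists, as $c^{(1)}\in C_1$.
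\end{itemize}
Write $u^{(j)}=c^{(j)}+z^{(j)}$. The $i$th symbol of the codeword is $(S_i,u^{(1)}_i,\dots,u^{(J)}_i)$, which takes at most $q_02^M\le q$ values.

\begin{lemma}\label{lem:rate}
The code carries at least $(M-O(1))\eps n$ message bits, where the implied constant is absolute.
\end{lemma}
\begin{proof}
Layer $j$ holds at least $m_j(\eps-2\gamma_j-3\cdot2^{-m_j/2})n$ bits. We claim that
\begin{equation}\label{eq:loss}
\sum_jm_j\gamma_j=O(\eps)\qquad\text{and}\qquad\sum_jm_j2^{-m_j/2}=O(\eps).
\end{equation}
For $j\le2$ we have $m_j\gamma_j=O(\ell)\cdot\eps/\ell=O(\eps)$. If $J=1$, the second bound follows from $M=O(\ell)$ and~\eqref{eq:M}. If $J\ge2$, every layer has $2^{-m_j/8}\le\eps$. Each remaining term in~\eqref{eq:loss} is then $O(\eps\cdot m\,2^{-m/8})$, with $m=m_{j-1}$ in the first sum and $m=m_j$ in the second. Each integer occurs at most twice among the $m_j$, and $\sum_mm\,2^{-m/8}$ converges. This proves the claim.

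The layers therefore hold $(M-O(1))\eps n$ bits in total. The masks take $O_q(\log n)$ bits to specify. When there are masks, $C_1$ has dimension at least $\eps n/4$, so it has room for them once $n$ is large.
\end{proof}

\begin{lemma}\label{lem:decode}
The message can be recovered in polynomial time from any subsequence of the codeword of length at least $\eps n$.
\end{lemma}
\begin{proof}
{\bf The algorithm}: Process the layers in the order $j=1,\dots,J$. The \emph{guide} for layer $j$ is $S$ if $j\le2$, and $u^{(j-1)}$ if $j\ge3$.
\begin{itemize}
\item[-] Take the component of the received word that corresponds to the guide, and embed it greedily in the guide. This assigns a position to each received symbol.
\item[-] Put the $j$th data component of each received symbol at its assigned position, subtract the entry of $z^{(j)}$ there, and erase all other positions.
\item[-] Decode $C_j$ to get $c^{(j)}$, and compute $u^{(j)}$. When $j=1$, also read off the masks.
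\end{itemize}

{\bf Analysis}: Suppose the layers before $j$ were decoded correctly. Then the guide and the mask for layer $j$ are known, and the guide has self-matching number at most $\gamma_jn$. By Lemma~\ref{lem:align}, at most $\gamma_jn$ symbols are assigned a wrong position. All other received symbols give the correct entry of $c^{(j)}$. The decoder of $C_j$ thus faces $e\le\gamma_jn$ errors and $s\le(1-\eps)n$ erasures. Since $2e+s\le(1-\eps+2\gamma_j)n$, it succeeds.
\end{proof}

Dividing the bound of Lemma~\ref{lem:rate} by $n\log q$ and using~\eqref{eq:M} gives the rate claimed in Theorem~\ref{thm:main}. For fixed $q$ and $\eps$, every ingredient is computable in time $\poly(n)$. This completes the proof.

Since $h(\eps)\ge\eps\log(1/\eps)$, comparison with Proposition~\ref{prop:bench} gives the following.

\begin{cor}
For every fixed $c>7/2$ and $q=\lceil\eps^{-c}\rceil$, as $\eps\to0$,
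\[
\Bigl(1-\frac{3}{2c}-o(1)\Bigr)\eps\ \le\ R_q(\eps)\ \le\ \Bigl(1-\frac1c+o(1)\Bigr)\eps.
\]
Moreover, there is $\eps_0>0$ such that for all $\eps\le\eps_0$ and all $q$ allowed by Theorem~\ref{thm:main}, the rate in that theorem is strictly larger than $\eps-2h(\eps)/\log q$.
\end{cor}

\section{Codes over alphabets of size $O(\eps^{-3/2})$}\label{sec:small}

When $q=O(\eps^{-3/2})$ there is no room for a separate data component, and the message must be carried by the sweeps themselves. Theorem~\ref{thm:words}(b) already gives codes of rate $1/(T\log q)=\Omega(\eps^3/\log(1/\eps))$. Concatenation with a Reed--Solomon code, as in~\cite{GW}, makes them efficient at the cost of a factor $\eps$.

\begin{thm}\label{thm:small}
Let $0<\eps\le1/4$. Over an alphabet of size $O(\eps^{-3/2})$ there is an infinite family of codes of rate $\Omega(\eps^4/\log(1/\eps))$ that correct a $1-\eps$ fraction of deletions. They can be constructed, encoded and decoded in time $n^{\poly(1/\eps)}$.
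\end{thm}

\noindent{\bf The code}:
Let $q=\lceil(6K/\eps)^{3/2}\rceil$, let $N$ be large and even, and let $Q=2^{N/2}$. Theorem~\ref{thm:words}(b) gives $Q^2$ inner words of length $b=TN$ with pairwise $\LCS$ at most $\eps b/6$. Index them by $[Q]\times\F_Q$. Encode the message as a Reed--Solomon codeword $(c_1,\dots,c_Q)$ over $\F_Q$ of dimension $k=\lceil\eps Q/6\rceil$, and replace $c_i$ by the inner word indexed by $(i,c_i)$.

The block length is $n=Qb$. The rate is at least $\eps/(12T\log q)$, which is as claimed because $T\le q^2$. The inner code is built in time $2^{\poly(q)N}=n^{\poly(1/\eps)}$.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Put $w=\lfloor\eps b/6\rfloor+1\le\eps b/3$ and $B=\lfloor b/w\rfloor\le6/\eps$. The received word $y$ has length at least $\eps n\ge3Qw$. We decode by a variant of Forney's threshold method~\cite{Forney}.

\medskip
{\bf The algorithm}:
\begin{itemize}
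\item[-] Cut the first $3Qw$ symbols of $y$ into $3Q$ pieces of length $w$. A piece is a subsequence of at most one inner word. If there is one, the piece votes for its index $(i,c)$.
\item[-] For each $\theta\in[B]$, keep the pairs with at least $\theta$ votes. Erase each coordinate $i$ that appears in no kept pair or in more than one, and run the Reed--Solomon decoder.
\item[-] Output a resulting codeword that contains $y$ as a subsequence.
\end{itemize}

{\bf Analysis}: Call a piece \emph{inside} if all its symbols come from one inner word of the transmitted codeword. Fewer than $Q$ pieces are not inside. An inside piece votes for a correct pair $(i,c_i)$, and each inner word accounts for at most $B$ inside pieces.

Let $g_\theta$ and $f_\theta$ be the numbers of correct and incorrect pairs with at least $\theta$ votes. Then $\sum_{\theta\le B}g_\theta>2Q$ and $\sum_{\theta\le B}f_\theta<Q$. So some $\theta$ has $g_\theta-f_\theta>Q/B\ge\eps Q/6$, that is, $g_\theta-f_\theta\ge k$. Erasing a coordinate with several pairs removes at most one correct pair and at least one incorrect pair, so it does not lower this difference. Correct entries thus outnumber errors by at least $k$, which is the condition for Reed--Solomon decoding to succeed.

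Finally, suppose two different codewords contain $y$. More than $Q$ pieces are inside for both, and each of these votes for a pair that the two codewords share. There are at most $k-1$ shared pairs, so there are at most $(k-1)B<Q$ such pieces. This contradiction shows that the output is unique.
\end{proof}

\section{An upper bound for small alphabets}\label{sec:upper}

Beame and Huynh-Ngoc~\cite{BH} showed that among any three permutations of $[q]$, two have a common subsequence of length $q^{1/3}$. Bukh and Zhou~\cite{BZ} extended this to words with repeated letters. We need a version in which repetitions are limited only locally.

\begin{lemma}\label{lem:three}
Let $x,y,z\in[q]^{n}$ have the same number of copies of each letter, and pairwise $\LCS$ at most $L$. Suppose each word is cut into at most $W$ intervals, called windows, and no letter occurs more than $r$ times in a window. Then
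\[
n^3\le6rq^2(L+2W)^3.
\]
\end{lemma}
\begin{proof}
Let $w_x(i)$ be the number of the window of $x$ that contains position $i$, and likewise for $y,z$. Put
\[
f_{xy}(i,j)=\LCS(x_1\cdots x_i,\ y_1\cdots y_j)+w_x(i)+w_y(j)\in[L+2W],
\]
and define $f_{xz},f_{yz}$ in the same way. All three summands are nondecreasing in $i$ and $j$. If $i<i'$, $j<j'$ and $(i',j')$ is a match, then $f_{xy}(i,j)<f_{xy}(i',j')$.

By convexity, there are at least $n^3/q^2$ triples $(i,j,k)$ with $x_i=y_j=z_k$. Map each to $(f_{xy}(i,j),f_{xz}(i,k),f_{yz}(j,k))$. It suffices to show that every fiber has at most $6r$ triples.

If two triples differ in all three coordinates, then two of the differences have the same sign, so their images differ. Hence every triple in the fiber of $(i_0,j_0,k_0)$ shares a coordinate with it. Consider those of the form $(i_0,j,k)$. By monotonicity, $f_{xy}(i_0,j)=f_{xy}(i_0,j_0)$ forces $j$ to lie in the window of $j_0$. Similarly $k$ lies in the window of $k_0$. Since $y_j=z_k=x_{i_0}$, the pairs $(j,k)$ lie in a grid of size at most $r\times r$. They have equal values of $f_{yz}$, so no two of them lie on one diagonal of the grid. There are therefore fewer than $2r$ of them. The other two coordinates are symmetric.
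\end{proof}

\begin{thm}\label{thm:upper}
For all $q\ge2$ and $0<\eps<1$, we have $R_q(\eps)\le16000\,q^2\eps^4$.
\end{thm}
\begin{proof}
Let $r=\lfloor1/(4000q^2\eps^3)\rfloor$. If $r<4$, then $q^2\eps^3>1/16000$ and the claim follows from the Singleton bound $R_q(\eps)\le\eps$. So assume $r\ge4$.

Let $C\subseteq[q]^n$ correct a $1-\eps$ fraction of deletions, with $\eps n\ge2$. Cut each codeword into $W\le\eps n+1$ windows of length at most $\lceil1/\eps\rceil\le2/\eps$. Call a window \emph{heavy} if some letter occurs more than $r$ times in it. Let $k=\lceil\eps n/r\rceil$.

A codeword with at least $k$ heavy windows has a subsequence $a_1^r\cdots a_k^r$, where $a^r$ denotes $r$ copies of the letter $a$. This has length at least $\eps n$, so no other codeword contains it. Hence there are at most $q^k$ such codewords.

From each remaining codeword, delete the heavy windows. This removes fewer than $(\eps n/r)(2/\eps)\le n/2$ symbols. If three of the shortened words had the same letter counts, Lemma~\ref{lem:three} would give
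\[
(n/2)^3\le6rq^2(4\eps n)^3,
\]
that is, $r\ge1/(3072q^2\eps^3)$, contrary to the choice of $r$. So at most $2(n+1)^q$ codewords remain.

Thus $|C|\le q^k+2(n+1)^q$, and $R_q(\eps)\le\eps/r\le5000\,q^2\eps^4$.
\end{proof}

\begin{rmk}
Suppose no letter occurs more than $r$ times in any $\lceil1/\eps\rceil$ consecutive positions of a codeword. Then there are no heavy windows, and the same argument gives $|C|\le2(n+1)^q$ unless $q^2\ge1/(384r\eps^3)$. For small $\eps$, the codewords in Theorem~\ref{thm:small} are concatenations of sweeps longer than $1/\eps$, so they have this property with $r=2$. Their alphabet is therefore optimal, up to a constant factor, for codes of this kind with any positive rate.
\end{rmk}

\section{Conclusion and open problems}\label{sec:open}

We have shown that greedy codes are not optimal against a high fraction of deletions, and that efficient algebraic codes do better. The following questions remain. As before, $q=\eps^{-c}$.
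\begin{enumerate}
\item What is the best constant $\alpha$ in~\eqref{eq:alpha} for large $c$? It lies in $[1,3/2]$. By the bound of~\cite{BZ} quoted in Section~\ref{sec:index}, a better index cannot take our scheme below $3/2$.

\item Does the rate $(1-\frac3{2c}-o(1))\eps$ extend to all $c>3/2$? This expression vanishes exactly where Theorem~\ref{thm:upper} takes effect. We need $c>7/2$ only because the algebraic-geometric codes require about $\eps^{-2}$ data letters.

\item For $c<3/2$, must the rate be smaller than every power of $\eps$? The difficulty lies with codewords that repeat letters many times within short intervals.

\item Can the greedy bound be exceeded by an exponential factor for moderate or small deletion fractions? There our index costs more than it saves.

\item Our codes also correct any mixture of $(1-\eps)n$ insertions and deletions, since this depends only on the $\LCS$~\cite{Lev66}. Can insertions be decoded in polynomial time at the rate of Theorem~\ref{thm:main}?
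\end{enumerate}

\appendix
\section{Omitted proofs}

Here we prove the statements of Section~\ref{sec:exis}.

\begin{proof}[Proof of Proposition~\ref{prop:bench}]
Let $k=\lceil\eps n\rceil$. A word has at most $\binom nk$ subsequences of length $k$, and each lies in at most $\binom nkq^{n-k}$ words of length $n$. So greedy selection gives at least $q^k/\binom nk^2$ codewords, which is the lower bound.

For the upper bound, let $s=\lceil\eps q\rceil\le2\eps q$. The $s$ most frequent letters of a codeword fill at least $k$ positions, so the codeword has a subsequence of length $k$ that uses at most $s$ letters. There are at most $2^qs^k$ such words, and each lies in at most one codeword.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mask}]
Put $\theta=2^{-m/4}$, $k=\lceil12\log n/m\rceil$ and $w=\lceil k/\theta\rceil\le2k/\theta$. Our list is a sample space on $mn$ bits with bias at most $\beta=2^{-mk}$. By~\cite{NN}, one of size $\poly(mn/\beta)=2^{O(m)}n^{O(1)}$ can be computed in time polynomial in that size. Under it, any system of $r$ linearly independent affine equations over $\F_2$ holds with probability at most $2^{-r}+\beta$.

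Call a strict off-diagonal chain $\{(i_t,j_t)\}_{t\le k}$ in $[n]\times[n]$ \emph{short} if the $i_t$ lie within $w$ consecutive positions, and so do the $j_t$. The number of short chains is at most
\[
n^2\binom wk^2\le n^2(2e/\theta)^{2k}\le n^2\bigl(30\cdot2^{m/2}\bigr)^k.
\]
Consider the directed graph with edges $i_t\to j_t$. Its in-degrees and out-degrees are at most one, so any cycle in the underlying graph is directed. The map $i_t\mapsto j_t$ is increasing and has no fixed point, so there is no directed cycle. Hence the $k$ equations $(c+z)_{i_t}=(c+z)_{j_t}$ impose $mk$ independent conditions on the bits of $z$, and they hold with probability at most $2\cdot2^{-mk}$. Since $30\le2^{m/4}$, the probability that some short chain consists of matches of $c+z$ is at most $2n^22^{-mk/4}\le2/n<1$.

Fix a $z$ for which this does not happen, and take a strict off-diagonal chain of $r$ matches of $c+z$. Split it into $\lfloor r/k\rfloor$ consecutive groups of $k$ matches, discarding the rest. Each group spans more than $w$ positions in one of the two coordinates, and different groups span disjoint intervals. So $\lfloor r/k\rfloor\le2n/w$, and $r\le2\theta n+k\le3\theta n$ for large $n$.

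To find a suitable $z$, compute $\sm(c+z)$ for each $z$ in the list, using the dynamic program for $\LCS$ with diagonal matches forbidden.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crude}]
Let $m\ge20$ be least with $3\cdot2^{-m/4}\le\eta/2$. Lemma~\ref{lem:mask} with $c=0$ gives a word $z$ over $O(\eta^{-4})$ letters with $\sm(z)\le\eta n/2$. Let $d=\lceil4/\eta\rceil$ and $\sigma_i=(z_i,\ i\bmod d)$.

Take an off-diagonal chain of matches of $\sigma$, and call an element \emph{flat} if it shares a coordinate with its predecessor. The other elements form a strict chain, so there are at most $\eta n/2$ of them. At a flat element $(i,j)$, the other coordinate has moved between two copies of one letter, so $i+j$ has grown by at least $d$. Hence there are at most $2n/d\le\eta n/2$ flat elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ag}]
The tower of~\cite{GS} contains a function field over $\F_Q$ of genus $g\le n/\sqrt Q$ with a rational place $P$ and $n_0=n-n/\sqrt Q$ further rational places. By~\cite{Shum}, the values at these places of a basis of any Riemann--Roch space $L(aP)$ with $a=O(n)$ can be computed in polynomial time.

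Let $a=n_0-d-g-1$. If $a<0$, the zero code has the required dimension. Otherwise evaluate $L(aP)$ at the $n_0$ places and pad with zeros to length $n$. The dimension is at least $a+1-g\ge n-d-3n/\sqrt Q$.

We decode by the basic algorithm of~\cite{SV}, ignoring the padding. Let $f$ be the transmitted function and $y$ the received word, with $s$ erasures and at most $e=\lfloor(d-s)/2\rfloor$ errors. Solve a linear system to find $\phi\ne0$ in $L((e+g)P)$ and $\psi\in L((a+e+g)P)$ with $\phi y=\psi$ at every unerased place. A solution exists, because $\dim L((e+g)P)>e$ and so some nonzero $\phi$ vanishes at all the errors.

For any solution, $\phi f-\psi$ has at least $n_0-s-e>a+e+g$ zeros, so it is zero. Therefore $y$ agrees with $f$ at every unerased place where $\phi$ does not vanish. There are at least $n_0-s-e-g>a$ such places, and they determine $f$.
\end{proof}

\end{document}
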